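# Approximating a convex body by few half-spaces, with applications to Gaussian space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every convex body in $\mathbb R^d$ can be approximated, up to relative volume $\varepsilon$ of the symmetric difference, by a polytope with at most $(C\sqrt d/\varepsilon)^{(d-1)/2}$ facets. We also construct bodies which require $(\sqrt d/\varepsilon)^{(1-o(1))d/2}$ facets as $d\to\infty$ and $\varepsilon\to0$. Thus the factor $d$ in the classical upper bound can be reduced to $\sqrt d$, but the dimension-free bound for the Euclidean ball does not extend to all bodies. For the Gaussian measure and a fixed small error, the number of half-spaces needed in the worst case is $2^{\Theta(d)}$.

Keywords and Phrases: polytopal approximation, symmetric difference, log-concavity, varentropy, Gaussian measure

AMS Subject Classification: 52A27, 52A23, 60D05

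## 1 Introduction

How many linear inequalities are needed to describe a convex set up to a small error? Let $N(d,\varepsilon)$ be the least $N$ such that every convex body $K\subset\mathbb R^d$ admits an intersection $P$ of at most $N$ closed half-spaces with $|K\triangle P|\le\varepsilon|K|$. No inclusion between $K$ and $P$ is required. Define $N_\gamma(d,\varepsilon)$ in the same way for arbitrary convex sets and the condition $\gamma(K\triangle P)\le\varepsilon$, where $\gamma$ is the standard Gaussian measure.

For fixed $d$, the order $\varepsilon^{-(d-1)/2}$ is classical [see Dudley (1974)]. The dependence on the dimension is less well understood. The best general upper bound known to us is
$$N(d,\varepsilon)\le(Cd/\varepsilon)^{(d-1)/2}\tag{1.1}$$
[see Gordon et al. (1995) and Naszódi et al. (2020)].

For polytopes inscribed in the ball, with vertices counted instead of facets, the factor $d$ is necessary [see Gordon et al. (1997)]. Ludwig et al. (2006) discovered that it disappears if the polytope may cross the sphere. Kur (2020) proved the corresponding result for facets, so that the ball needs only $(C/\varepsilon)^{(d-1)/2}$ of them. By the asymptotic formula of Ludwig (1999), the same holds for a fixed smooth body of positive curvature, once $\varepsilon$ is below a threshold depending on the body. Recently, Gorodzha et al. (2026) showed that the cube has an exponential vertex barrier and can be harder to approximate than the ball. These results leave open whether $N(d,\varepsilon)$, for fixed $\varepsilon$, is exponential in $d$ or as large as $d^{d/2}$.

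The Gaussian problem was studied by De et al. (2024). For fixed small $\varepsilon$ they obtained
$$2^{\Omega(\sqrt d)}\le N_\gamma(d,\varepsilon)\le2^{O(d\log d)},\tag{1.2}$$
with the lower bound again coming from the ball.

We close both gaps. The correct factor in (1.1) is $\sqrt d$, up to $1+o(1)$ in the exponent, and both sides of (1.2) can be replaced by $2^{\Theta(d)}$. One step in our proofs is a radial reduction like the one which Eckle et al. (2016) use for inference on the modes of a density. Section 2 recalls it and presents the upper bounds. Section 3 describes convex sets which are hard to approximate. The proofs are collected in Section 4.

## 2 Upper bounds

Throughout, $d\ge2$, $\|\cdot\|$ is the Euclidean norm, $B$ is its unit ball and $K^\circ$ is the polar of $K$. Constants $c,C>0$ are universal unless stated otherwise, and may change from line to line.

### 2.1 The radial reduction revisited

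Eckle et al. (2016) order the observations in a wedge by their projected distance from its vertex. Under a constant density, the $d$th power of the normalized distance is uniformly distributed. A multivariate comparison thereby becomes a one-dimensional comparison along rays. In polar coordinates on $\mathbb R^k$, this principle reads
$$|A|=|B|\int_{S^{k-1}}\int_0^\infty\mathbf 1_A(\rho e)\,k\rho^{k-1}\,d\rho\,de,\tag{2.1}$$
where $de$ is the uniform probability measure. If $K\subset\mathbb R^d$ contains the origin in its interior and has gauge $\|\cdot\|_K$, put
$$\phi(x)=d(\|x\|_K-1),\qquad K_t=\{\phi\le t\}=(1+t/d)K.\tag{2.2}$$
Then $|K|\le|K_t|\le e^t|K|$ for $t\ge0$. An error of order $\varepsilon$ in $\phi$ therefore corresponds to a relative error of order $\varepsilon$ in volume. Moreover, it suffices to approximate any one of the sets $K_t$, so we may average over $t$. We use this passage between sets and functions for both the upper and the lower bound.

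### 2.2 Smoothing a maximum of affine functions

For affine functions $\ell_1,\dots,\ell_n$ on $\mathbb R^d$, a bandwidth $h>0$ and offsets $b\in\mathbb R^n$, define
$$\psi_{h,b}=h\log\sum_{i=1}^ne^{(\ell_i+b_i)/h}.\tag{2.3}$$
The next result shows that the offsets can absorb the systematic part of the smoothing error, however large $n$ is. Let $F(s)=1/(1+e^s)$.

**Theorem 2.1.** *Let $\phi=\max_i\ell_i$, and let $g$ be a bounded log-concave function with compact support and positive integral. If $\sigma>0$ and $0<h\le\sigma/(4\sqrt d)$, there is $b\in\mathbb R^n$ such that*
$$\int\big|F(\psi_{h,b}/\sigma)-F(\phi/\sigma)\big|\,g\le\frac{3h\sqrt d}{\sigma}\int F(\phi/\sigma)\,g .$$

We obtain $b$ by increasing the bandwidth continuously and recalibrating each offset along the way. The remaining error is governed by the standard deviation of the logarithm of a log-concave density, which is at most $\sqrt d$.

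### 2.3 Approximation by few half-spaces

A random perturbation turns (2.3) back into a maximum of affine functions, of which only $C^dh^{-(d-1)/2}$ have to be kept. For the ball, random half-spaces were used by Nazarov (2003) and Kur (2020). Theorem 2.1 takes the place of the rotational symmetry in their constructions.

**Theorem 2.2.** *For all $0<\varepsilon<1$,*
$$N(d,\varepsilon)\le\big(C\sqrt d/\varepsilon\big)^{(d-1)/2}.$$

**Theorem 2.3.** *For all $e^{-d}\le\varepsilon<1$,*
$$N_\gamma(d,\varepsilon)\le(C/\varepsilon)^{d-1}.$$

## 3 Lower bounds

### 3.1 Geometrical preparations

Let $\Lambda\subset\mathbb R^2$ be the triangular lattice with minimal distance one, and let $H$ be the Voronoi hexagon of the origin. The convex function
$$v(z)=\max_{a\in\Lambda}\big(\langle a,z\rangle-\tfrac12\|a\|^2\big)=\tfrac12\|z\|^2-\tfrac12\operatorname{dist}(z,\Lambda)^2$$
is affine on each hexagon $a+H$. Put $v_\omega(z)=\omega^{-2}v(\omega z)$, and let $D(z,s)$ be the open disc with centre $z$ and radius $s$. For convex $u$, the Laplacian $\Delta u$ is a non-negative measure.

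**Definition 3.1.** A *weight* is a smooth $\Lambda$-periodic function $\chi\ge0$ which vanishes near the edges of the hexagons. A point $z$ is *$\kappa$-regular* for $u$ if $|u-v_\omega-\ell|\le\kappa\omega^{-2}$ on $D(z,3/\omega)$ for some affine $\ell$.

The function $v_\omega$ is rigid in the following sense. If a convex function resembles it on a large scale and has little curvature inside the hexagons, then it resembles it around most individual hexagons.

**Theorem 3.2.** *For $A\ge1$ and $\kappa>0$ there are a weight $\chi$ and $\eta>0$ with the following property. Let $\omega\ge1/\eta$, and let $u:\mathbb R^2\to\mathbb R$ be convex with*
$$\sup_{D(0,A+3)}|u-v_\omega|\le\eta,\qquad\int_{D(0,A+2)}\chi(\omega z)\,\Delta u(dz)\le\eta .$$
*Then all points of $D(0,A)$ outside a set of area at most $\kappa$ are $\kappa$-regular for $u$.*

### 3.2 A body which needs many facets

Our example is built from a sum of almost $d/2$ copies of $v_\omega$ in separate pairs of coordinates. This sum fluctuates around a quadratic function by about $\sqrt d\,\omega^{-2}$. If that quantity is much larger than $\varepsilon$, an approximating polytope must reproduce the hexagons. We show that a typical facet then determines the hexagon in almost every pair of coordinates.

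**Theorem 3.3.** *For every $\delta>0$ there are $d_0$ and $\varepsilon_0>0$ such that, for all $d\ge d_0$ and $0<\varepsilon\le\varepsilon_0$,*
$$N(d,\varepsilon)\ge\big(\sqrt d/\varepsilon\big)^{(1-\delta)d/2}.$$

Together with Theorem 2.2, this gives
$$\log N(d,\varepsilon)=(1+o(1))\,\frac d2\log\frac{\sqrt d}{\varepsilon}$$
as $d\to\infty$ and $\varepsilon\to0$, at any relative speed.

### 3.3 The Gaussian case

Here the example is the epigraph of a quadratic function perturbed by a random cubic form.

**Theorem 3.4.** *There are universal constants $c,d_0,\varepsilon_0>0$ such that $N_\gamma(d,\varepsilon)\ge e^{cd}$ for all $d\ge d_0$ and $0<\varepsilon\le\varepsilon_0$.*

Consequently, $N_\gamma(d,\varepsilon)=2^{\Theta(d)}$ for every fixed $\varepsilon\le\varepsilon_0$. We do not determine how the constant in this exponent depends on $\varepsilon$, nor the lower-order terms of $\log N(d,\varepsilon)$. Approximation with few vertices is not treated here.

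## 4 Proofs

We use the following known results.

- **(A)** If $X$ has a log-concave density $f$ on $\mathbb R^d$, then $\operatorname{Var}\log f(X)\le d$. This is due to Nguyen and to Wang [see Fradelizi et al. (2016)].
- **(B)** Every convex body has an affine image $K$, with barycentre $0$, such that $K$ and $dK^\circ$ are each covered by $C^d$ translates of $\sqrt dB$ [Milman and Pajor (2000)].
- **(C)** Every convex body has a translate $K$ with $|K||K^\circ|\le|B|^2$ (the Blaschke–Santaló inequality).
- **(D)** Marginals of log-concave functions are log-concave [Prékopa (1973)].
- **(E)** For $W\in C_c^\infty(\mathbb R^2)$ and $s>0$,
$$|\{|\Delta W|>s\}|\le Cs^{-1}\big(\|W_{11}-W_{22}\|_1+\|W_{12}\|_1\big).$$
This is the weak type $(1,1)$ bound for the Beurling transform, which maps $\bar\partial^2W$ to $\partial\bar\partial W$ [see Astala et al. (2009), Chapter 4].

### 4.1 Proofs of the results of Section 2

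**Proof of Theorem 2.1.** For $s>0$ and $b\in\mathbb R^n$, put
$$\pi_i=e^{(\ell_i+b_i-\psi_{s,b})/s},\qquad f=F(\psi_{s,b}/\sigma)\,g .$$
Then $\sum_i\pi_i=1$, $\partial_{b_i}\psi_{s,b}=\pi_i$ and $\partial_s\psi_{s,b}=-\sum_i\pi_i\log\pi_i$. Since $\psi_{s,b}$ is convex and $\log F$ is concave and decreasing, $f$ and all $\pi_i$ are log-concave.

Let $(X,I)$ have joint density proportional to $\pi_i(x)f(x)$. By (A), applied conditionally on $I$, we have $\operatorname{Var}(\log(\pi_If)(X)\mid I)\le d$. By (A) again, $\mathbb E\operatorname{Var}(\log f(X)\mid I)\le\operatorname{Var}\log f(X)\le d$. Hence
$$\mathbb E\operatorname{Var}\big(\log\pi_I(X)\mid I\big)\le4d.\tag{4.1}$$

Fix $h_0\in(0,h)$ and solve
$$b_i'(s)=\mathbb E\big[\log\pi_I(X)\mid I=i\big],\qquad b(h_0)=0,$$
where the expectation refers to the parameters $(s,b(s))$. The right-hand side is smooth. As $g$ has compact support, it grows at most linearly in $b$, so the solution exists on $[h_0,h]$. Along this solution,
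$$\frac{d}{ds}\psi_{s,b(s)}(x)=\sum_i\pi_i(x)\big(b_i'(s)-\log\pi_i(x)\big).$$
By (4.1), this derivative evaluated at $X$ has mean absolute value at most $2\sqrt d$. Write $f_s$ for $f$ along the solution. Since $|F'|\le F$, we obtain $\int|\partial_sf_s|\le(2\sqrt d/\sigma)\int f_s$. Gronwall's inequality gives
$$\|f_h-f_{h_0}\|_1\le\big(e^{2h\sqrt d/\sigma}-1\big)\int f_{h_0}\le2.7\,\frac{h\sqrt d}\sigma\int f_{h_0}.$$
Finally, $0\le\psi_{h_0,0}-\phi\le h_0\log n$, so the assertion holds if $h_0$ is small enough. $\square$

In the next two lemmas, $K$ is a polytope with $0$ in its interior, $\phi$ and $K_t$ are given by (2.2), and
$$V=\big|4K+dK^\circ+2\sqrt dB\big|.$$
The first lemma is a variant of the argument of Dudley (1974).

**Lemma 4.1.** *Let $0<h\le1$, and let $L\subset4K$ be compact and convex. Consider any family of pairs $(x,y)$ such that $y\in dK^\circ\setminus\{0\}$ and $x$ maximizes $\langle y,\cdot\rangle$ on $L$. There is a subfamily of at most $Vh^{-(d-1)/2}$ pairs $(x_j,y_j)$ such that every pair $(x,y)$ in the family satisfies, for some $j$,*
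$$\langle y,x-x_j\rangle\le hd/4\quad\text{and}\quad\langle y_j,x_j-x\rangle\le hd/4 .$$

**Proof.** Associate with $(x,y)$ the segment $\{x+\lambda y:1\le\lambda\le1+\sqrt d/\|y\|\}$, which has length $\sqrt d$. Choose a maximal subfamily whose segments have mutual distances greater than $\sqrt{hd}$. The cylinders of radius $\sqrt{hd}/2$ around them are disjoint and lie in the set defining $V$. Each cross-section contains a cube of side $\sqrt h$, which proves the bound on their number.

By maximality, for every pair there are $j$ and $\lambda,\lambda'\ge1$ with $\|(x-x_j)+(\lambda y-\lambda'y_j)\|^2\le hd$. The inequality $4\langle p,q\rangle\le\|p+q\|^2$ gives
$$\lambda\langle y,x-x_j\rangle+\lambda'\langle y_j,x_j-x\rangle\le hd/4,$$
and both inner products are non-negative. $\square$

**Lemma 4.2.** *Let $\mu$ have a log-concave density with values in $(0,1]$. Let $0<\sigma\le d$ and $0<h\le\min\{1,\sigma/(4\sqrt d)\}$. There are $t\in[0,\sigma]$ and an intersection $P$ of at most $Ce^{2d}Vh^{-(d-1)/2}$ half-spaces such that*
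$$\mu(K_t\triangle P)\le C\,\frac{h\sqrt d}\sigma Z+C\,4^d\exp(-e^d)\,h|K|,\qquad Z=\int_{4K}F(\phi/\sigma)\,d\mu .$$

**Proof.** We shall have $P\subset4K$, so we restrict $\mu$ to $4K$. Write $\phi=\max_i\ell_i$, where $\ell_i=\langle y_i,\cdot\rangle-d$ and the $y_i$ are the vertices of $dK^\circ$. Let $\psi=\psi_{h,b}$ be given by Theorem 2.1.

*Step 1: a random polyhedron.* Let $G_i$ be independent with $\mathbb P(G_i\le s)=\exp(-e^{-s})$. Put $\Psi=\max_i(\ell_i+b_i+hG_i)$ and $P_t=\{\Psi\le t\}$. The classical max-stability of this distribution gives
$$\mathbb P(x\in P_t)=\exp\big(-e^{(\psi(x)-t)/h}\big).\tag{4.2}$$
Thus $\Psi(x)$ is distributed as $\psi(x)+hG_1$. We have $|F(s+u)-F(s)|\le(e^{|u|}-1)F(s)$, and $\mathbb Ee^{a|G_1|}\le1+Ca$ for $0\le a\le1/4$. With Theorem 2.1 this yields
$$\int_{\mathbb R}\mathbb E\mu(P_t\triangle K_t)\,\frac{|F'(t/\sigma)|}\sigma\,dt=\mathbb E\int\big|F(\Psi/\sigma)-F(\phi/\sigma)\big|\,d\mu\le C\,\frac{h\sqrt d}\sigma Z .$$
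Since $|F'|\ge1/6$ on $[0,1]$, we can fix $t\in[0,\sigma]$ with
$$\mathbb E\mu(P_t\triangle K_t)\le Ch\sqrt d\,Z/\sigma.\tag{4.3}$$
If $\psi>t$ on all of $K_t$, then (4.2) shows that the left-hand side is at least $\mu(K_t)/2$, and $P=\emptyset$ will do. Otherwise fix $x_0\in K_t$ with $\psi(x_0)\le t$. The event $\mathcal A=\{x_0\in P_t\}$ has probability at least $1/e$.

*Step 2: discarding half-spaces.* Apply Lemma 4.1 to $K$ and all pairs with $\langle y,x\rangle=d$. Let $Q$ be the intersection of the resulting half-spaces $\{\langle y_j,\cdot\rangle\le d+t\}$. Every $x\in\partial K$ satisfies $\langle y_j,x\rangle\ge d(1-h/4)$ for some $j$. Therefore
$$K_t\subset Q\subset(1+h)K_t\subset4K,\qquad|Q\setminus K_t|\le4^dh|K|.$$

Put $L=Q\cap\{\psi\le t+hd\}$, and let $x_i$ maximize $\ell_i$ on $L$. Keep the $i$th half-space of $P_t$ only if it does not contain $L$. This has probability at most $\exp\{(\ell_i(x_i)+b_i-t)/h\}$.

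Apply Lemma 4.1 to the pairs $(x_i,y_i)$, and let $\mathcal J$ index the subfamily. The expected number of half-spaces kept is at most
$$e^{d/4}\sum_{j\in\mathcal J}\sum_ie^{(\ell_i(x_j)+b_i-t)/h}=e^{d/4}\sum_{j\in\mathcal J}e^{(\psi(x_j)-t)/h}\le e^{5d/4}Vh^{-(d-1)/2}.\tag{4.4}$$

*Step 3: the error.* Let $P$ be the intersection of $Q$ with the half-spaces kept. Then $P\supset P_t\cap Q$ and $P\cap L=P_t\cap L$. Hence
$$P\triangle K_t\subset(P_t\triangle K_t)\cup\big(P\setminus(L\cup K_t)\big).$$
For $x\in Q\setminus L$, the segment from $x_0$ to $x$ contains a non-random point $x'\in L$ with $\psi(x')=t+hd$. On $\mathcal A$, the inclusion $x\in P$ implies $x'\in P\cap L\subset P_t$. By (4.2),
$$\mathbb E\big[\mathbf 1_{\mathcal A}\,\mu\big(P\setminus(L\cup K_t)\big)\big]\le\exp(-e^d)\,|Q\setminus K_t|.\tag{4.5}$$
Condition on $\mathcal A$ and apply Markov's inequality to (4.3)–(4.5). This gives a realization satisfying both assertions. $\square$

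**Proof of Theorem 2.2.** At a cost of $\varepsilon/2$, we may replace $K$ by an inscribed polytope. We then put it in the position (B), so that $V\le C^d|7\sqrt dB|\le C^d$. Apply Lemma 4.2 with Lebesgue measure, $\sigma=1/2$ and $h=c\varepsilon/\sqrt d$. By (2.2),
$$Z\le\int\min\{1,e^{-2\phi}\}=\int_0^\infty2e^{-2s}|K_s|\,ds\le2|K|.$$
For small $c$ we obtain $|K_t\triangle P|\le\varepsilon|K_t|/2$. The polytope $(1+t/d)^{-1}P$ therefore approximates $K$, and it has at most $C^dh^{-(d-1)/2}$ facets. $\square$

**Proof of Theorem 2.3.** A set of Gaussian measure at most $\varepsilon$ is approximated by $\emptyset$. Since $\gamma(\|x\|>4\sqrt d)\le e^{-3d}\le\varepsilon/4$, any other convex set can be replaced, at a cost of $\varepsilon/2$, by a polytope $K\subset4\sqrt dB$ with $|K|\ge\gamma(K)\ge e^{-d}/2$.

Translate as in (C). Then $K\subset8\sqrt dB$, and the measure becomes $\mu=\mathcal N(a,I)$ with $\|a\|\le4\sqrt d$. As $dK^\circ\supset\sqrt dB/8$, we have $V\le C^d|dK^\circ|\le C^d$. Also $|K|\le C^d$ and $Z\le1$. Lemma 4.2 with $\sigma=\sqrt d/10$ and $h=c\varepsilon^2$ gives $\mu(K_t\triangle P)\le Ch$.

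Put $\lambda=1+t/d\le1+1/(10\sqrt d)$. The density of $\mathcal N(\lambda a,\lambda^2I)$ with respect to $\mu$ has second moment
$$\big(1-(\lambda^2-1)^2\big)^{-d/2}\exp\Big(\frac{(\lambda-1)^2\|a\|^2}{2-\lambda^2}\Big)\le2 .$$
By the Cauchy–Schwarz inequality, $\mu(K\triangle\lambda^{-1}P)\le C\sqrt h\le\varepsilon/2$ for small $c$. The number of half-spaces is at most $C^dh^{-(d-1)/2}$. $\square$

### 4.2 Proof of Theorem 3.2 and further results

The first lemma is a stable form of the classical rigidity of planar tilings whose vertices have degree three.

**Lemma 4.3.** *For every $\tau>0$ there is a weight $\chi$ such that, for every convex $u:\mathbb R^2\to\mathbb R$ and every $z$,*
$$\min_{\alpha\in\mathbb R,\ \ell\text{ affine}}\ \sup_{D(z,3)}|u-\alpha v-\ell|\le\int_{D(z,9)}(\chi+\tau)\,d\Delta u .$$

**Proof.** Take weights $\chi_n$ which equal $n$ at distance at least $1/n$ from the edges. Suppose that $(u_n,z_n)$ violates the inequality for $\chi_n$. Lattice translations change $v$ by affine functions, so we may assume $z_n\to z_*$. After subtracting a supporting function and rescaling, we have $u_n\ge u_n(z_n)=0$ and $\Delta u_n(D(z_n,9))=1$.

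The mean of $u_n$ over the circle of radius $\rho<9$ about $z_n$ is convex in $\rho$, vanishes at $0$, and has derivative at most $1/(2\pi\rho)$. It is therefore at most $1/(2\pi)$. By subharmonicity, $u_n\le C$ on $D(z_n,8)$. A subsequence thus converges locally uniformly on $D(z_*,8)$ to a convex function $u$.

The left-hand sides are bounded, and hence so are the integrals $\int_{D(z_n,9)}\chi_n\,d\Delta u_n$. It follows that $\Delta u=0$ inside the hexagons, so $u$ is affine on each of them. Across an edge, $\nabla u$ jumps by a multiple of the unit normal. The three jumps around a vertex sum to zero, which forces the three multiples to agree. The edges of the hexagons meeting $D(z_*,4)$ form a connected graph, so $u=\alpha v+\ell$ on that disc. The left-hand sides therefore tend to zero, although they exceed $\tau$. $\square$

**Proof of Theorem 3.2.** Let $\tau>0$, take $\chi$ from Lemma 4.3, and let $\eta\le1/9$. Put
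$$E(z)=\omega^2\int_{D(z,9/\omega)}\big(\chi(\omega x)+\tau\big)\,\Delta u(dx).$$
By scaling, there are $\alpha(z)$ and an affine $\ell_z$ with
$$|u-\alpha(z)v_\omega-\ell_z|\le E(z)\,\omega^{-2}\quad\text{on }D(z,3/\omega).\tag{4.6}$$
The first hypothesis implies $\Delta u(D(0,A+2))\le C_A$. Hence $\int_{D(0,A+1)}E\le C_A(\eta+\tau)$.

Let $\nu$ be the convolution of the uniform density on $H$ with a smooth even probability density on the unit disc, and let $\nu_\omega=\omega^2\nu(\omega\,\cdot)$. Since $H$ is a fundamental domain of $\Lambda$, we have $\nabla^2(v_\omega*\nu_\omega)=I$. For $w=(u-v_\omega)*\nu_\omega$, inequality (4.6) gives
$$\big\|\nabla^2w(z)-(\alpha(z)-1)I\big\|\le CE(z).\tag{4.7}$$
Moreover, $|w|\le\eta$ on $D(0,A+2)$, and $w+\|\cdot\|^2/2$ is convex. Thus $\|\nabla w\|\le3\sqrt\eta$ on $D(0,A+1)$.

Let $\zeta$ be a smooth cutoff which equals one on $D(0,A)$ and is supported in $D(0,A+1)$. For $W=\zeta w$ we obtain
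$$\|W_{11}-W_{22}\|_1+\|W_{12}\|_1\le C_A(\tau+\sqrt\eta).$$
By (E) and Markov's inequality, $|\Delta w|\le s$ and $E\le s$ on $D(0,A)$ outside a set of area $C_A(\tau+\sqrt\eta)/s$. At such points, (4.7) gives $|\alpha(z)-1|\le Cs$. Since $v_\omega$ is within $C\omega^{-2}$ of an affine function on $D(z,3/\omega)$, these points are $Cs$-regular by (4.6). Choose first $s$, and then $\tau$ and $\eta$, sufficiently small. $\square$

Let $\theta_1,\theta_2$ be the basis dual to a basis of $\Lambda$ consisting of unit vectors. The integers $\langle\theta_1,a\rangle$ and $\langle\theta_2,a\rangle$ determine $a\in\Lambda$, and $\max_H\langle\theta_l,\cdot\rangle=2/3$ for $l=1,2$.

**Lemma 4.4.** *Let $\kappa\le2^{-12}$, and let $z$ be $\kappa$-regular for a convex function $u$. Suppose that $\omega z\in a+H$ has distance at least $\sqrt\kappa$ from the edges. If the affine function $\ell_0$ supports $u$ at $z$, then for $l=1,2$,*
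$$\sup\Big\{\omega\langle\theta_l,x\rangle:\ (u-\ell_0)(x)\le\tfrac18\omega^{-2}\Big\}-\tfrac23\ \in\ \langle\theta_l,a\rangle+\big[0,\tfrac13\big].$$

**Proof.** By scaling and translation, we may take $\omega=1$ and $a=0$, so that $v=0$ on $H$. Let $\ell$ be as in Definition 3.1. Then $\ell-\ell_0\ge-\kappa$ on $D(z,\sqrt\kappa)$ and $|\ell(z)-\ell_0(z)|\le\kappa$. Hence $\|\nabla(\ell-\ell_0)\|\le2\sqrt\kappa$, and
$$|u-\ell_0-v|\le8\sqrt\kappa\le\tfrac18\quad\text{on }D(z,3).$$
The convex set $\{u-\ell_0\le1/8\}$ therefore contains $H$. Its intersection with $D(z,3)$ lies in $\{v\le1/4\}\subset\frac32H\subset D(z,2)$. By convexity the whole set lies in $\frac32H$, and the assertion follows. $\square$

**Lemma 4.5.** *Let $X$ have a log-concave density, and let $f$ be concave on its support, with values in $(-\infty,\infty]$. Let $0<p<1$, and suppose that $f(X)\in\mathbb Z+[0,\frac12)$ with probability at least $1-p$. Then there is an integer $n_*$ such that $f(X)\in[n_*,n_*+\frac12)$ with probability at least $1-3\sqrt p$.*

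**Proof.** By (D), the function $S(t)=\mathbb P(f(X)\ge t)$ is log-concave. From $S(n+\frac12)^2\ge S(n)S(n+1)$ we get
$$S(n+\tfrac12)\big(S(n)-S(n+\tfrac12)\big)\le S(n+\tfrac12)-S(n+1).$$
The right-hand sides sum to at most $p$. Let $n_*$ be the least integer with $S(n_*+\frac12)<\sqrt p$. By the display, the intervals $[n,n+\frac12)$ with $n<n_*$ have total probability at most $\sqrt p$. The same holds for $n>n_*$, by the choice of $n_*$. $\square$

### 4.3 Proofs of Theorems 3.3 and 3.4

It suffices to prove both bounds eventually along every sequence with $d\to\infty$ and $\varepsilon\to0$. All limits below refer to such a sequence. Fix a smooth function $\Theta$ with $0\le\Theta'\le1$, $\Theta(s)=s$ for $|s|\le1$, and $\Theta'(s)=0$ for $|s|\ge2$.

**Proof of Theorem 3.3.** Fix $\delta\in(0,1/10)$, on which constants may now depend. We prove the bound with $4\delta$ in place of $\delta$. Put
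$$m=\lfloor(1-\delta)d/2\rfloor,\quad k=d-2m,\quad\omega^2=(\sqrt m/\varepsilon)^{1-2\delta},\quad\beta=\sqrt\varepsilon+m^{-1/2}.$$

Let $\tilde v$ be the convolution of $v$ with a standard even mollifier of radius $\beta$, and let $\tilde v_\omega=\omega^{-2}\tilde v(\omega\,\cdot)$. Then $\tilde v=v$ at distance more than $\beta$ from the edges, and
$$\big|\tilde v_\omega(z)-\tfrac12\|z\|^2\big|\le\omega^{-2},\qquad\|\nabla\tilde v_\omega(z)-z\|\le\omega^{-1},\qquad0\preceq\nabla^2\tilde v_\omega\preceq(C/\beta)I .$$
The probability density $p\propto e^{-\tilde v_\omega}$ is within constant factors of the standard normal density on $\mathbb R^2$.

Let $X=(X_1,\dots,X_m)$ have independent blocks with density $p$, and let $\mu$ be its law. Define
$$\phi(z)=\sum_{j=1}^m\big(\tilde v_\omega(z_j)-\mathbb E\tilde v_\omega(X_j)\big),\qquad K=\big\{(z,w)\in\mathbb R^{2m}\times\mathbb R^k:\ \|w\|\le1-\phi(z)/k\big\}.$$
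Then $K$ is a convex body. Suppose that $P$ is an intersection of $N$ half-spaces with $|K\triangle P|\le\varepsilon|K|$.

For fixed $M$, put $W_M=\{|\phi|\le M\sqrt m\}$. Then $\mu(W_M^c)\le C/M^2$. Eventually $\|\nabla\phi\|\le C\sqrt m$ on $W_M$, with $C$ independent of $M$.

*Step 1: reduction along a ray.* Put $R=(1-\phi/k)_+$. We have $R^k\le e^{-\phi}$ everywhere. On $W_M$ we eventually have $1/2\le R\le2$ and $R^k\ge e^{-\phi-\phi^2/k}\ge c_Me^{-\phi}$. By (2.1), there is a unit vector $e\in\mathbb R^k$ with
$$\int\!\!\int_0^\infty\mathbf 1_{K\triangle P}(z,\rho e)\,k\rho^{k-1}\,d\rho\,dz\le\varepsilon\int R^k .$$

Write those constraints of $P$ which bound $\rho$ from above as $\rho\le1-\ell_i(z)/k$. There is at least one, since otherwise every fibre in $\rho$ would be empty or unbounded. Put $\psi=\max_i\ell_i$ and $r=\psi-\phi$.

Each fibre is empty or an interval with right endpoint $1-\psi(z)/k$. On $W_M$, the inner integral is therefore at least
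$$R^k\min\Big\{1,\Big|1-\big(1-\tfrac r{kR}\big)_+^k\Big|\Big\}\ge cR^k\min\{1,|r|\}.$$
Consequently,
$$\int_{W_M}\min\{1,|r|\}\,d\mu\le C_M\varepsilon.\tag{4.8}$$

*Step 2: removing steep functions.* Let $\xi$ be uniform on the sphere of radius $\sqrt\beta$ in $\mathbb R^{2m}$. For $z\in W_M$, the bounds on $\nabla\phi$ and $\nabla^2\phi$ give $|\phi(z+\xi)-\phi(z)|\le C_1$ with probability at least $15/16$.

Call $\ell_i$ steep if $\|\nabla\ell_i\|>(C_1+2)\sqrt{2m/\beta}$. For such a function and large $m$, we have $\langle\nabla\ell_i,\xi\rangle\ge C_1+2$ with probability at least $1/8$.

Suppose that a steep function attains the maximum $\psi(z)$ at a point $z\in W_M$ with $|r(z)|<1$. Then, with probability at least $1/16$, the point $z+\xi$ lies in $W_{M+1}\cap\{r\ge1\}$ and the density of $\mu$ there is at least $e^{-C_1}$ times its value at $z$. By Fubini's theorem and (4.8), such points $z$ have measure at most $C_M\varepsilon$.

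We may therefore delete all steep functions and retain (4.8). From now on $\|\nabla\psi\|^2\le Cm/\beta$, and $r(X)\to0$ in probability.

*Step 3: curvature inside the hexagons.* Fix $A$, $M$ and a weight $\chi$. Let $q$ be the product of $\chi(\omega\,\cdot)$ with a fixed non-negative cutoff which equals one on $D(0,A+2)$. Eventually $\tilde v_\omega$ is locally affine on the support of $q$. The function $a=\Delta(qp)/p$ satisfies $|a|\le C\omega^2$ and $\mathbb Ea(X_j)=0$. In this step, constants also depend on $A$, $M$ and $\chi$.

Let $\zeta\ge0$ be a smooth cutoff which equals one on $[-M,M]$ and vanishes outside $[-M-1,M+1]$. Put $G=\zeta(\phi/\sqrt m)\,\Theta(r)$. By Hölder's inequality, (4.8) and Hoeffding's inequality,
$$\Big|\mathbb E\Big[G(X)\sum_ja(X_j)\Big]\Big|\le C\varepsilon^{1-\delta}\omega^2\sqrt m=C\varepsilon^\delta m^{1-\delta}=o(m).\tag{4.9}$$
For $z_j$ in the support of $q$, the distributional Laplacian in the $j$th block is
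$$\Delta_jG=\zeta\Theta'\,\Delta_j\psi+\zeta\Theta''\|\nabla_jr\|^2+\frac{2\zeta'\Theta'}{\sqrt m}\langle\nabla_j\phi,\nabla_jr\rangle+\frac{\zeta''\Theta}{m}\|\nabla_j\phi\|^2 .$$
Multiply by $q(z_j)$, sum over $j$ and integrate against the density of $\mu$. After integration by parts, the left-hand side is the expectation in (4.9). Since $\Theta''(r)=0$ for $|r|\le1$, the last three terms contribute at most $C\varepsilon m/\beta+C\sqrt{m/\beta}=o(m)$ in absolute value. Hence
$$\frac1m\sum_j\mathbb E\int\zeta\,\Theta'\,qp\;d\Delta_j\psi(\cdot,X_{-j})\to0,\tag{4.10}$$
where $X_{-j}$ consists of all blocks other than the $j$th.

*Step 4: most sections are regular.* Let $J$ be uniform on $\{1,\dots,m\}$ and independent of $X$. The function $u=r(\cdot,X_{-J})+\tilde v_\omega$ differs from $\psi(\cdot,X_{-J})$ by a constant, so it is convex.

Convex functions which converge in measure to $\|\cdot\|^2/2$ converge locally uniformly. As $r(X)\to0$ in probability, it follows that $\sup_{D(0,A+3)}|u-v_\omega|\to0$ in probability.

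In particular, with probability at least $1-C/M^2-o(1)$, the factor $\zeta\Theta'$ in (4.10) equals one throughout $D(0,A+2)$. Since $M$ is arbitrary,
$$\int_{D(0,A+2)}\chi(\omega z)\,\Delta u(dz)\to0\quad\text{in probability}.$$

These conclusions hold for every $A$ and $\chi$, and $X_J$ is independent of $u$. By Theorem 3.2, for fixed $A$ and $\kappa\le2^{-12}$, the hypotheses of Lemma 4.4 fail at $z=X_J$ with probability at most
$$C/A^2+CA^2\sqrt\kappa+o(1).\tag{4.11}$$

*Step 5: a facet determines the hexagons.* Let $\Xi_j\in\Lambda$ be the centre of the hexagon containing $\omega X_j$. We may assume that the $\ell_i$ are distinct. Let $Y$ be the almost surely unique index with $\ell_Y(X)=\psi(X)$. On the convex set $\{\psi=\ell_i\}$, define
$$f_{ijl}(z)=\sup\Big\{\omega\langle\theta_l,x\rangle:\ x\in\mathbb R^2,\ (\psi-\ell_i)(x,z_{-j})\le\tfrac18\omega^{-2}\Big\}-\tfrac23 .$$
This function is concave, because $\psi-\ell_i$ is convex. By Lemma 4.4 and (4.11), choosing first $A$ large and then $\kappa$ small, we obtain
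$$\mathbb P\Big(f_{YJl}(X)\in\langle\theta_l,\Xi_J\rangle+[0,\tfrac13]\ \text{ for }l=1,2\Big)\to1 .$$

Given $Y=i$, the vector $X$ has a log-concave density. Apply Lemma 4.5 for each $(i,j,l)$ and average, using the concavity of the square root. This yields functions $\hat\Xi_j(Y)$ with
$$\frac1m\sum_j\mathbb P\big(\hat\Xi_j(Y)=\Xi_j\big)\to1 .$$
The $\Xi_j$ are independent, and each of their values has probability at most $C\omega^{-2}$. Writing $\mathrm{MI}$ for mutual information, Fano's inequality gives
$$\log N\ge\mathrm{MI}(\Xi_1,\dots,\Xi_m;Y)\ge\sum_j\mathrm{MI}(\Xi_j;Y)\ge\sum_j\Big(\mathbb P(\hat\Xi_j=\Xi_j)\log\frac{\omega^2}C-\log2\Big).$$
The right-hand side equals $(1-o(1))\,m\log\omega^2$. It is therefore eventually at least $(1-4\delta)\frac d2\log(\sqrt d/\varepsilon)$. $\square$

**Proof of Theorem 3.4.** Put $m=d-1$. Let $X$ be standard normal in $\mathbb R^m$, with density $g$.

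*Step 1: the convex set.* Take a symmetric array $T_{abc}$ which vanishes if two indices coincide, and whose entries with $a<b<c$ are independent random signs divided by $m$. For unit vectors $x,y,z$, the form $T(x,y,z)=\sum T_{abc}x_ay_bz_c$ is a Rademacher sum with variance at most $6/m^2$. By Hoeffding's inequality and a net argument, we can fix the signs so that
$$|T(x,y,z)|\le C_0m^{-1/2}\|x\|\|y\|\|z\|\quad\text{for all }x,y,z.\tag{4.12}$$
Put $U(z)=T(z,z,z)/6$. Then $\nabla^2U(z)=T(\cdot,\cdot,z)$ has trace zero, $\mathbb EU(X)^2\le m$, and $\mathbb E\|\nabla^2U(X)\|_{HS}^2=(1+o(1))m$.

With $\lambda=1/(2C_0)$, the function $\phi(z)=\frac12(\|z\|^2-m)+\lambda U(z)$ is convex on $2\sqrt mB$. Hence
$$K=\big\{(z,t):\ \|z\|\le2\sqrt m,\ \sqrt m\,t\ge\phi(z)\big\}$$
is convex.

Suppose that $P$ is an intersection of $N$ half-spaces with $\gamma(K\triangle P)\le\varepsilon$. Write its lower bounds on $t$ as $\sqrt m\,t\ge\ell_i(z)$, and put $\psi=\max_i\ell_i$ and $r=\psi-\phi$. Each fibre of $P$ is empty or an interval with left endpoint $\psi(z)/\sqrt m$. The variables $\phi(X)/\sqrt m$ are tight, and $\mathbb P(\|X\|\le2\sqrt m)\to1$. It follows that $r(X)/\sqrt m\to0$ in probability.

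*Step 2: removing steep functions.* Let $\xi\sim\mathcal N(0,m^{-1/2}I)$ be independent of $X$. The law of $X+\xi$ has bounded $\chi^2$-divergence from that of $X$, so $r(X+\xi)=o_P(\sqrt m)$. Moreover, $\mathbb E(U(X+\xi)-U(X))^2\le C\sqrt m$, which gives
$$\phi(X+\xi)-\phi(X)=\tfrac12\sqrt m+o_P(\sqrt m).$$
By convexity, $\langle\nabla\psi(X),\xi\rangle\le\sqrt m$ with probability tending to one. On the event $\|\nabla\psi(X)\|>m^{3/4}$, this inequality fails with conditional probability at least $1/8$. That event therefore has probability $o(1)$. We delete all $\ell_i$ with $\|\nabla\ell_i\|>m^{3/4}$ and retain $r(X)=o_P(\sqrt m)$.

*Step 3: integration by parts.* Put $M(z)=\nabla^2U(z)-\frac\lambda2I$ and $G=\sqrt m\,\Theta(r/\sqrt m)$. Since $U$ is multilinear,
$$\sum_{a,b}\partial_a\partial_b(M_{ab}\,g)=\Big(6U-\tfrac\lambda2(\|z\|^2-m)\Big)g .$$
The bracket has $L^2(g)$-norm $O(\sqrt m)$, while $G$ has norm $o(\sqrt m)$. Hence $\int g\,\langle M,d\nabla^2G\rangle=o(m)$, where matrices are paired by the trace inner product. In the sense of distributions,
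$$\nabla^2G=\Theta'\,(\nabla^2\psi-\nabla^2\phi)+m^{-1/2}\Theta''\,\nabla r\otimes\nabla r .$$
By (4.12), we have $\|M\|_{op}\le C(1+\|z\|/\sqrt m)$ and $\|\nabla r\|\le m^{3/4}+C\|z\|(1+\|z\|/\sqrt m)$. As $\Theta''$ vanishes with probability tending to one, the last term contributes $o(m)$.

Furthermore, $\langle M,\nabla^2\phi\rangle=\lambda\|\nabla^2U\|_{HS}^2-\lambda m/2$ has mean $(\lambda/2+o(1))m$ and $L^2(g)$-norm $O(m)$. As $\Theta'=1$ with probability tending to one, we conclude that
$$\int\Theta'g\,\langle M,d\nabla^2\psi\rangle=\big(\tfrac\lambda2+o(1)\big)m.\tag{4.13}$$

*Step 4: counting.* The measure $\nabla^2\psi$ is carried by at most $N^2$ pieces of hyperplanes $\{\ell_i=\ell_j\}$. On a piece with unit normal $n$, it equals $\|\nabla\ell_i-\nabla\ell_j\|\,n\otimes n$ times surface measure. By (4.12),
$$\langle M(z),n\otimes n\rangle=\langle y,z\rangle-\lambda/2$$
for a vector $y$ with $\|y\|\le C_0/\sqrt m$.

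Put $s=\lambda m/(2C_0^2)$, so that eventually $s\ge1$. The integral of $g$ over any hyperplane is at most one. Completing the square therefore gives, for every hyperplane $\Pi$,
$$\int_\Pi\big(\langle y,z\rangle-\tfrac\lambda2\big)_+\,g\le\int_\Pi e^{s(\langle y,z\rangle-\lambda/2)}g\le\exp\Big(\frac{s^2C_0^2}{2m}-\frac{s\lambda}2\Big)=\exp\Big(-\frac{\lambda^2m}{8C_0^2}\Big).$$
The left-hand side of (4.13) is thus at most $2m^{3/4}N^2\exp\{-\lambda^2m/(8C_0^2)\}$. This forces $N\ge e^{cd}$ for a universal $c>0$. $\square$
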